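\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\sn}{\par\smallskip\noindent}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\an}{^{\rm an}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title[Frobenius degree and forms over function fields]{The Frobenius degree
of valued fields and forms in many variables over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We prove that over a field of transcendence degree $m$ over $\Q$, $\R$ or
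$\Q_p$, a form of degree $d$ has a nontrivial zero once the number of variables
exceeds a bound depending only on $d$ and $m$, provided that $d$ is odd or the
field is not formally real. This extends the theorems of Brauer, Peck and Birch
from $p$-adic fields and number fields to function fields over them. In
particular, a finitely generated field is a Brauer field if and only if it is
not formally real. To treat the primes dividing $d$, we develop an idea of
Kuhlmann and Rzepka into a degree of imperfection for valued fields of mixed
characteristic, which equals $1$ exactly for the deeply ramified ones. It also
yields a necessary and sufficient condition for such bounds to exist over an
arbitrary complete base field of rank 1 and mixed characteristic.
\end{abstract}
\maketitle

\section{Introduction}
This paper deals with forms in many variables over function fields, and with
an invariant of valued fields that gives access to them.

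A \textbf{diagonal form} of degree $d$ over a field $F$ is a form
$\langle a_1,\ldots,a_n\rangle=\sum a_iX_i^d$ with $a_i\in F^\times$. It is
\textbf{isotropic} if it has a nontrivial zero over $F$. We write $\tau_d(F)$
for the supremum of the numbers of variables of the anisotropic ones. Following
\cite{BDS,LS}, $F$ is a \textbf{Brauer field} if $\tau_d(F)$ is finite for all
$d$, and a \textbf{Birch field} if it is finite for all odd $d$. Over a Brauer
field, every system of forms in sufficiently many variables has a nontrivial
zero \cite{Br}. Over a Birch field, this is true for forms of odd degrees
\cite{Bi1}. The $p$-adic fields are Brauer fields. By Peck \cite{Pe}, number
fields are Birch fields, and the totally imaginary ones are Brauer fields. We
are concerned with the following problems:
\sn
1) Are function fields over $\Q_p$ Brauer fields?
\sn
2) Do the results for number fields hold for all finitely generated fields?
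\smallskip

Function fields over finite or algebraically closed fields are Brauer fields by
the theory of Tsen, Lang and Nagata \cite{La1,Na}; see \cite[\S1.3]{Lam} for a
list of examples. That theory needs a ground field over which $r$ forms of
degree $d$ in $O_d(r)$ variables always have a common zero. Over $\Q_p$ and
$\Q$, the published bounds for arbitrary systems grow faster than linearly in
$r$ (see e.g.\ \cite{Wo}), and linear results such as \cite{RM} have
nonsingularity hypotheses. Quadratic forms are special, since their zeros
descend from extensions of odd degree. Leep \cite{Le} combined this with a
theorem of Heath-Brown \cite{HB} to determine $\tau_2$ for $p$-adic function
fields; for curves over number fields, see \cite{LPS}. Our interest is in
$d\geq3$. Here Pumpl\"un \cite{Pu} studied zeros over certain overfields of the
function field of a $p$-adic curve. For the function field itself we know of no
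published bound, even for cubic forms over $\Q_p(t)$ or $\Q(t)$.

If $d$ is even and $F$ is formally real, then $\tau_d(F)=\infty$. In all other
cases we call $F$ \textbf{admissible} (for $d$). We let $\tau_{d,m}(K)$ be the
supremum of $\tau_d(F)$ over all admissible extensions $F|K$ of transcendence
degree at most $m$. Both problems have a positive answer:

\begin{theorem}\label{main}
For all $d\geq2$ and $m\geq0$ there is a number $N(d,m)$ such that
$\tau_{d,m}(K)\leq N(d,m)$ for $K=\Q$, for $K=\R$, and for $K=\Q_p$ with any
prime $p$.
\end{theorem}

\begin{corollary}\label{systems}
Let $F$ have transcendence degree at most $m$ over $\Q$, $\R$ or $\Q_p$. Take
$r$ forms over $F$ of positive degrees at most $d$. Assume that $F$ is not
formally real, or that all degrees are odd. If the number of variables exceeds
a bound depending only on $r$, $d$ and $m$, then the forms have a common
nontrivial zero over $F$.
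\end{corollary}

\begin{corollary}\label{fg}
Every finitely generated field is a Birch field. It is a Brauer field if and
only if it is not formally real.
\end{corollary}

For $K=\R$ and odd $d$, Theorem~\ref{main} is due to Lang \cite{La2}, with the
bound $d^m$. For even $d$ it is a qualitative form of his conjecture that
nonreal function fields in $m$ variables over $\R$ are $C_m$. Our bounds are
far larger than $d^m$, and we do not try to optimize them.

\smallskip
The proof begins with the completions of a function field at all of its rank 1
valuations. These may admit defect extensions, and when the residue
characteristic $p$ divides $d$, zeros cannot simply be lifted from the residue
field. We use an idea from the work of Kuhlmann and Rzepka \cite{KR} on deeply
ramified fields. They let the $p$-th power map modulo $p$ play the part of the
Frobenius. As it is additive, a weak approximation by $p$-th powers can be
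iterated to an approximation modulo $p$ \cite[Proposition 4.4]{KR}. With this
they show that deep ramification survives every algebraic extension, whatever
its defect \cite[Theorem 1.5]{KR}.

Deeply ramified fields are analogues of perfect fields. For function fields we
need an analogue of the degree $[K:K^p]$. Take a valued field $(K,v)$ of rank 1
and mixed characteristic $(0,p)$, with value group $vK\subseteq\R$ and residue
field $Kv$. Elements $a_1,\ldots,a_n\in K^\times$ are
\textbf{$\delta$-dependent in degree $e$} if there is $x\in K^n\setminus\{0\}$
with
\[
v\sum_i a_ix_i^e\ \geq\ \min_i v(a_ix_i^e)+\delta .
\]
The \textbf{Frobenius degree} $\fd(K,v)$ is the least $\nu$ such that, for some
$\delta>0$, any $\nu+1$ elements of $K^\times$ are $\delta$-dependent in degree
$p$. It is $\infty$ if there is no such $\nu$.

\begin{theorem}\label{fd}
Take $(K,v)$ of rank 1 and mixed characteristic $(0,p)$.
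\sn
1) We have $\fd(K,v)=1$ if and only if $(K,v)$ is deeply ramified. If $v$ is
discrete, then $\fd(K,v)\leq p\,[Kv:(Kv)^p]$.
\sn
2) The Frobenius degree does not change under completion.
\sn
3) If $(F,v)$ is an extension of rank 1 and of transcendence degree at most
$m$, then $\fd(F,v)\leq p^m\fd(K,v)$.
\end{theorem}

For $m=0$ and Frobenius degree $1$, part 3) is the rank 1 case of
\cite[Theorem 1.5]{KR}. The Frobenius degree accounts exactly for the $p$-part
of our problem:

\begin{theorem}\label{transfer}
Let $(K,v)$ be complete of rank 1 and mixed characteristic $(0,p)$. Write
$d=p^ad'$ with $p\nmid d'$. The following are equivalent:
\sn
a) $\tau_{d,m}(K)$ is finite,
\sn
b) $(vK:d'vK)$ and $\tau_{d',m}(Kv)$ are finite, and so is $\fd(K,v)$ if $a>0$.
\end{theorem}

For instance, if $d$ is a power of $p$, then a) holds for all $m$ when $K$ is
deeply ramified, and when $v$ is discrete and $[Kv:(Kv)^p]$ is finite.

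\smallskip
Section~\ref{sectfd} contains the valuation theory. In Section~\ref{sectfr} we
pass from the completions to the function field. For quadratic forms over
curves, this passage can be made by patching on the Berkovich curve
\cite{Me}, which relies on a transitive group action. Instead, we glue
approximate zeros on a bounded number of summands of the form and then apply
Newton's method. Over $\Q$ this gives nonsingular local solutions of a system
of equations. In Section~\ref{sectpf} we solve that system by the circle
method, using the decoupling theorem of \cite{GOZZ}.

\section{Preliminaries}
We fix $d\geq2$ and $m\geq0$. Until Section~\ref{sectcor}, all fields other
than residue fields of valuations have characteristic $0$.

\subsection{Diagonal forms}
Sums of forms are always taken in disjoint sets of variables. If
$f_1,\ldots,f_r$ are disjoint summands of a diagonal form $f$ and $f_i(x_i)\ne0$
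for all $i$, we call $\langle f_1(x_1),\ldots,f_r(x_r)\rangle$ a
\textbf{subform} of $f$. This relation is transitive, and $f$ is isotropic if
one of its subforms is.

\begin{lemma}\label{basic}
1) Any $k$ equations $\sum_ic_{ij}X_i^e=0$ over $F$ in $(\tau_e(F)+1)^k$
variables have a common nontrivial solution.
\sn
2) If $(H,v)$ is henselian and $e$ is invertible in $Hv$, then
$\tau_e(H)\leq(vH:evH)\,\tau_e(Hv)$.
\sn
3) If $F$ is admissible, then so is the residue field of every valuation ring
and of every regular local ring with quotient field $F$.
\end{lemma}
\begin{proof}
1): Solve the first equation on disjoint blocks of $\tau_e(F)+1$ variables,
multiply each solution by a new variable, and use induction.

2): If there are more coefficients than stated, then $\tau_e(Hv)+1$ of them
have the same value modulo $evH$. Scale them to units and lift a zero of the
residue form by Hensel's Lemma.

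3): A field with a formally real residue field is formally real. A regular
local ring is dominated by a valuation ring of its quotient field with the same
residue field.
\end{proof}

If $(F|K,v)$ has transcendence degree at most $m$, then the rational rank of
$vF/vK$ and the transcendence degree of $Fv|Kv$ add up to at most $m$. In
particular,
\begin{equation}\label{index}
(vF:evF)\ \leq\ e^m\,(vK:evK).
\end{equation}

\subsection{Models and absolute values}\label{sectmod}
A \textbf{polarized scheme} over $K$ will mean a nonempty smooth projective
$K$-scheme $X$ of dimension at most $m$, not necessarily connected, with a very
ample line bundle $L$ such that the spaces $A_n=H^0(X,L^n)$ satisfy
$A_n=A_1^n$ for $n\geq1$. It is a \textbf{model} of $F|K$ if $X$ is integral
with function field $F$.

A \textbf{form on $X$} is a diagonal form $f=\langle a_1,\ldots,a_r\rangle$ of
degree $d$ with $a_i\in A_d$. It is \textbf{base point free} if the $a_i$ have
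no common zero. A \textbf{zero of level $N$} is a zero of the polynomial map
\begin{equation}\label{Phi}
\Phi_N:\ (A_N)^{\oplus r}\longrightarrow A_{d(N+1)},\qquad
x\mapsto\sum a_ix_i^d .
\end{equation}
It is \textbf{nonsingular} if the differential of $\Phi_N$ is surjective there.
Such a zero is nontrivial, and it remains nonsingular when summands are added
to $f$. If $X$ is a model of $F|K$ and $0\ne z\in A_1$, we identify $f$ with
the form $z^{-d}f$ over $F$. Changing $z$ multiplies the coefficients by a
$d$-th power. A nontrivial zero of any level makes $f$ isotropic over $F$.

Suppose that $K$ carries a nontrivial nonarchimedean absolute value, or that
$K=\R$. A point $y$ of $X\an$ is a point of $X$ together with an absolute value
on its residue field $\kappa(y)$ which extends that of $K$. We write $H_y$ for
the completion of $\kappa(y)$. Fix a basis $(\zeta_i)$ of $A_1$. For $g\in A_n$
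we put $|g|_y=|g/\zeta_i^n|_y$, where $\zeta_i$ is a basis element of largest
absolute value at $y$. The functions $y\mapsto|g|_y$ embed $X\an$ as a closed
subset in a product of compact intervals, so $X\an$ is compact
(cf.\ \cite{Be}).

Throughout, we set
\[
c=2m+1,\qquad B=\{b\in\Z_{\geq0}^c\mid b_1+\ldots+b_c=dc\},\qquad J=|B| .
\]
\begin{lemma}\label{mono}
Every monomial in $z_1,\ldots,z_c$ of degree at least $(d^2-1)cM$ is divisible
by $z^{(d-1)Mb}$ for some $b\in B$.
\end{lemma}
\begin{proof}
Its exponents $e_i$ satisfy $\sum\lfloor e_i/((d-1)M)\rfloor\geq(d+1)c-c$.
\end{proof}

\subsection{Results from analysis}\label{sectan}
The following will be needed only for $K=\Q$. We write
$\mathbf e(t)=e^{2\pi it}$, $|x|$ for the maximum norm, and $\|t\|_\Z$ for the
distance from $t$ to $\Z$. The parameter $P$ is a large integer. Estimates
containing $\eps$ hold for every $\eps>0$, and implied constants may depend on
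$\eps$ and on the forms.

\begin{theorem}[Guo, Oh, Zhang, Zorin-Kranich]\label{dec}
Let $Q=(Q_1,\ldots,Q_R)$ be integral quadratic forms in $n$ variables, and $C$
a positive integer such that for all subspaces $I\subseteq\R^n$,
\[
\dim\{\beta\in\R^R\mid \beta\cdot Q\mbox{ vanishes on }I\}\ \leq\ C\codim I .
\]
Set $s=4C+2$. Then uniformly in $z$, the equation $Q(x_1)+\ldots+Q(x_s)=z$ has
$\ll P^{sn-2R+\eps}$ integral solutions with $|x_i|\leq P$.
\end{theorem}
\begin{proof}
By \cite[Theorem 1.1]{GOZZ}, the $\ell^sL^s$ decoupling exponent of $Q$ is
\[
\Gamma=\max_{n'\leq n,\ k\leq R}\Big((2n'-\mathfrak d_{n',k})
\Big(\frac12-\frac1s\Big)-\frac{2(R-k)}s\Big).
\]
Here $\mathfrak d_{n',k}$ is the least number of variables on which $k$
independent combinations of the $Q_i$ depend after restriction to a subspace of
dimension $n'$. These combinations vanish on a subspace of codimension
$n-n'+\mathfrak d_{n',k}$. Hence $4k\leq(s-2)(2(n-n')+\mathfrak d_{n',k})$,
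which says that the maximum is attained at $n'=n$, $k=0$. For
$T(\alpha,\xi)=\sum_{|x|\leq P}\mathbf e(\alpha\cdot Q(x)+\xi\cdot x)$,
\cite[Corollary 2.1]{GOZZ} gives
$\iint|T|^s\ll P^{s\Gamma+n+\eps}=P^{(s-1)n-2R+\eps}$. The number of solutions
is at most $\int|T(\alpha,0)|^sd\alpha$. As $s$ is even, this is
$\ll P^n\iint|T|^s$ by orthogonality.
\end{proof}

Let $\Phi$ be a system of $R$ integral forms of degree $d$ in $n$ variables.
Let $S(\alpha)$ be the \emph{average} of $\mathbf e(\alpha\cdot\Phi(x))$ over
the integral $x$ with $|x|\leq P/2$. Similarly, $S_{a,q}$ is the average of
$\mathbf e(a\cdot\Phi(x)/q)$ over $x$ modulo $q$, and
$I(\gamma)=\int_{|x|\leq1/2}\mathbf e(\gamma\cdot\Phi(x))\,dx$. The major arcs
$\mathfrak M(\delta)$ consist of the $\alpha=a/q+P^{-d}\gamma$ with
$\gcd(a,q)=1$ and $q,|\gamma|\leq P^\delta$. They are disjoint for small
$\delta$. We quote three facts from \cite[\S2, Lemma 4.3, Lemma 5.1]{Bi2},
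none of which requires $n$ to be large.
\sn
{\bf (B1)} Let $\Psi$ be the symmetric multilinear map with
$\Psi(x,\ldots,x)=d!\,\Phi(x)$. Then $|S(\alpha)|^{2^{d-1}}$ is $\ll P^\eps$
times the proportion of the integral $(h_1,\ldots,h_{d-1})$, $|h_j|\leq2P$,
for which $\|\alpha\cdot\Psi(h_1,\ldots,h_{d-1},e_i)\|_\Z\leq1/P$ for all
standard basis vectors $e_i$.
\sn
{\bf (B2)} If the differential of $\Phi$ is surjective at some point, there is
$\kappa>0$ such that $S(\alpha)\ll P^{-\kappa\delta}$ outside of
$\mathfrak M(\delta)$, for every small $\delta$.
\sn
{\bf (B3)} On $\mathfrak M(\delta)$ we have
$S(\alpha)=S_{a,q}I(\gamma)+O(P^{2\delta-1})$.
\smallskip

Finally, take a complex projective manifold of dimension $m$ and a line bundle
$L$ with a metric of positive curvature form $\omega$. Give $A_n=H^0(L^n)$ the
$L^2$-norm for the volume form $\omega^m/m!$. For an orthonormal basis $(e_i)$
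of $A_n$, we have uniformly on the manifold
\begin{equation}\label{tian}
\sum_i|e_i|^2=(1+o(1))\,n^m
\end{equation}
as $n\to\infty$ \cite{Ze}. By \cite[Theorem 1.1]{Fi}, the adjoint of the
multiplication $\mu:A_a\otimes A_b\to A_{a+b}$ satisfies, uniformly in $g$ as
$a,b\to\infty$,
\begin{equation}\label{finski}
\|\mu^*g\|^2=(1+o(1))\Big(\frac{ab}{a+b}\Big)^m\|g\|^2 .
\end{equation}
Both statements extend at once to finite disjoint unions of manifolds, and they
are trivial for $m=0$.

\section{Valued fields of finite Frobenius degree}\label{sectfd}
In this section, valuations have rank 1 and mixed characteristic, and $vp=1$.
If $q$ is a power of $p$, then
\begin{equation}\label{frob}
v\Big(\big(\textstyle\sum_ix_i\big)^q-\sum_ix_i^q\Big)\ \geq\ 1+\min_i vx_i^q .
\end{equation}

\subsection{Approximation by $p$-th powers}
The next result extends \cite[Proposition 4.4]{KR}, and the iteration in its
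proof is taken from there.

\begin{proposition}\label{span}
Assume that $\fd(K,v)=\nu<\infty$. Take $q=p^a$ with $a\geq1$, and $0<\eps<1$.
Then there are at most $\nu^a$ elements $t_j\in K^\times$ such that every
$b\in K$ can be written as
\[
b=\sum_jt_jc_j^q+r\quad\mbox{with}\quad v(t_jc_j^q)\geq vb-\eps,\quad
vr\geq vb+1-\eps .
\]
\end{proposition}
\begin{proof}
First let $a=1$; dependence will refer to degree $p$. Take $\delta$ as in the
definition of $\nu$, and $\eps_k=4^k\eps_0>0$ with
$\eps_{\nu+1}\leq\min\{\delta,\eps\}$. Choose $k\leq\nu+1$ maximal such that
some $t_1,\ldots,t_k$ are not $\eps_k$-dependent. Then $1\leq k\leq\nu$. Put
$\eta=\eps_k$.

For $b\ne0$, the elements $b,-t_1,\ldots,-t_k$ are $4\eta$-dependent. So there
is a sum $bx^p-\sum t_jx_j^p$ of value at least $\mu+4\eta$, where $\mu<\infty$
is the least value of its terms. We have $v(bx^p)<\mu+\eta$, since otherwise
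the $t_j$ would be $\eta$-dependent. Dividing by $x^p$, we obtain
\[
b=\sum_jt_jc_j^p+r,\qquad v(t_jc_j^p)\geq vb-\eta,\quad vr\geq vb+3\eta .
\]
We expand $r$ in the same way, and continue until the remainder has value at
least $vb+1$. By (\ref{frob}), the terms belonging to one $t_j$ can be merged
into a single term, with an error of value at least $vb+1-\eta$.

To pass from $q$ to $pq$, expand $b$ with exponent $q$ and tolerance $\eps/2$.
Then expand each $c_j$ with exponent $p$ and tolerance $\eps/2q$, and apply
(\ref{frob}) to its $q$-th power.
\end{proof}

\subsection{Proof of Theorem~\ref{fd}}
1): If $(K,v)$ is deeply ramified, then $vK$ is $p$-divisible and every unit is
a $p$-th power modulo $p$ \cite[Theorem 1.2, Lemma 4.1]{KR}. So any two
elements are $1$-dependent in degree $p$. Conversely, let $\fd(K,v)=1$. Since
$b$ and $-1$ are $\delta$-dependent, every $b\ne0$ satisfies
$v(b-x^p)\geq vb+\delta$ for some $x$. Hence $vK$ is $p$-divisible, and $(K,v)$
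is deeply ramified by \cite[Proposition 4.4, Theorem 1.2]{KR}.

Let $v$ be discrete and $k=[Kv:(Kv)^p]$ finite. Among $pk+1$ elements, $k+1$
have the same value modulo $pvK$. After scaling them to units, their residues
are linearly dependent over $(Kv)^p$. So the least positive value serves as
$\delta$.
\sn
2): The inequality defining $\delta$-dependence is preserved when the $a_i$ and
$x_i$ are multiplied by elements sufficiently close to $1$.
\sn
3): By part 2), we may replace $K$ by its completion $\hat K$ and $F$ by
$F.\hat K\subseteq\hat F$. Let $\nu=\fd(K,v)$ be finite, and take
$a_1,\ldots,a_n\in F^\times$ with $n=p^m\nu+1$. Let $V_N$ be the $K$-span of the
monomials of degree at most $N$ in the $a_i$. For large $N$, its dimension is a
polynomial in $N$ of degree at most $m$. So we can fix $N$ with
\[
n\dim V_N\ >\ \nu\dim V_{pN+1}.
\]
Set $\eps=1/(2p+4)$. As $K$ is complete, $V_N$ has a basis $(e_j)$ such that
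$v\sum y_je_j\leq\min v(y_je_j)+\eps$ for all $y_j\in K$
\cite[\S2.6]{BGR}. Choose a basis $(f_l)$ of $V_{pN+1}$ with the same property
and write $a_ie_j^p=\sum_lb_{ijl}f_l$. Then
$v(b_{ijl}f_l)\geq v(a_ie_j^p)-\eps$. By Proposition~\ref{span}, we expand
$b_{ijl}=\sum_kt_kc_{ijlk}^p+r_{ijl}$ with at most $\nu$ elements $t_k$. The
linear system
\[
\sum_{i,j}c_{ijlk}\,y_{ij}=0\qquad\mbox{for all }l,k
\]
has more unknowns than equations. Take a nontrivial solution in $K$, and put
$x_i=\sum_jy_{ij}e_j$ and $\mu=\min v(a_iy_{ij}^pe_j^p)$. Then
$\min v(a_ix_i^p)\leq\mu+p\eps$. Modulo elements of value at least
$\mu+1-2\eps$, (\ref{frob}) gives
\[
\sum_ia_ix_i^p\ \equiv\ \sum_{i,j}y_{ij}^pa_ie_j^p\ \equiv\
\sum_{l,k}t_kf_l\sum_{i,j}(c_{ijlk}y_{ij})^p\ \equiv\ 0 .
\]
Thus $a_1,\ldots,a_n$ are $\frac12$-dependent in degree $p$.\qed

\subsection{Diagonal forms over complete fields}
\begin{proposition}\label{wild}
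Let $(H,v)$ be complete and $d=qd'$ with $q=p^a$, $a\geq1$ and $p\nmid d'$. If
$\nu=\fd(H,v)$ and $\tau_{d'}(H)$ are finite, then
$\tau_d(H)<(\tau_{d'}(H)+1)^{(4a+1)\nu^a}$.
\end{proposition}
\begin{proof}
Put $n=(\tau_{d'}(H)+1)^{\nu^a}$ and take $b_1,\ldots,b_n\in H^\times$. Write
$b_i=\sum_jt_jc_{ij}^q+r_i$ as in Proposition~\ref{span}, with $\eps=\frac12$.
By part 1) of Lemma~\ref{basic}, there is $x\ne0$ with
$\sum_ic_{ij}x_i^{d'}=0$ for all $j$. Modulo elements of value at least
$\min v(b_ix_i^d)+\frac12$,
\[
\sum_ib_ix_i^d\ \equiv\ \sum_jt_j\Big(\sum_ic_{ij}x_i^{d'}\Big)^q\ =\ 0 .
\]
So any $n$ elements are $\frac12$-dependent in degree $d$.

It follows by induction that any $n^k$ elements are $\frac k2$-dependent.
Indeed, split them into $n$ blocks and form in each block a sum that witnesses
$\frac{k-1}2$-dependence. If one of these $n$ sums is zero, we are done.
Otherwise, we use that they are $\frac12$-dependent.

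For $k=4a+1$ we obtain a sum $s=\sum b_ix_i^d$ with a term, say
$b_1x_1^d\ne0$, such that $v(s/b_1x_1^d)>2a=2vd$. By Hensel's Lemma,
$1-s/b_1x_1^d=\lambda^d$ for some $\lambda\in H^\times$. Replacing $x_1$ by
$\lambda x_1$ gives a nontrivial zero.
\end{proof}

\begin{corollary}\label{U}
Let $H$ be the completion of a rank 1 extension of $(K,v)$ of transcendence
degree at most $m$.
\sn
1) Under condition b) of Theorem~\ref{transfer}, $\tau_d(H)$ is bounded in
terms of $d$, $m$ and the numbers appearing there.
\sn
2) There is $U(d,m)\geq1$ such that $\tau_d(H)\leq U(d,m)$ if $K=\Q_p$ for any
$p$. The same bound holds if instead $K=k((t))$, with $k$ a $C_1$ field of
characteristic $0$.
\end{corollary}
\begin{proof}
For 1), combine part 2) of Lemma~\ref{basic}, (\ref{index}), Theorem~\ref{fd}
and Proposition~\ref{wild}. In 2), the field $Hv$ is $C_{m+1}$ \cite{La1,Na},
and $(vH:evH)\leq e^{m+1}$ for all $e$. The Frobenius degree enters only if
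$K=\Q_p$ with $p\mid d$, and then $\fd(H,v)\leq d^{m+1}$.
\end{proof}

\section{Forms on projective schemes}\label{sectfr}
In Sections~\ref{sectcov} and~\ref{sectglue}, $X$ is a polarized scheme over a
field $K$ with an absolute value as in Section~\ref{sectmod}.

\subsection{Refining open coverings}\label{sectcov}
The next lemma imitates the colouring of a barycentric subdivision by
dimension. The number $c$ of colours does not depend on the covering.

\begin{lemma}\label{colour}
Let $(U_\alpha)$ be an open covering of $X\an$. There are finite families
$G_1,\ldots,G_c$ in some $A_n$, and an index $\alpha(g)$ for each member $g$,
such that $\mu(y):=\max_g|g|_y$ is positive for all $y$, and:
\sn
1) if $|g|_y\geq\mu(y)/2$, then $y\in U_{\alpha(g)}$,
\sn
2) for all $y$ and $k$, at most one member of $G_k$ has $|g|_y\geq\mu(y)/2$.
\end{lemma}
\begin{proof}
Let $\mathcal L$ be the set of functions $\frac1n\log|g|+\lambda$ with
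$n\geq1$, $g\in A_n$ and $\lambda\in\R$; the value $-\infty$ is allowed. It is
closed under rational convex combinations.
\sn
{\it Step 1. There are $\ell_1,\ldots,\ell_r\in\mathcal L$ and $\gamma>0$ such
that $\ell=\max\ell_i$ is finite everywhere and each set
$\{\ell_i\geq\ell-\gamma\}$ lies in some $U_{\alpha(i)}$.}

By compactness, the covering has a finite refinement defined by conditions on
finitely many functions $|g_j|$. We may assume that all $g_j$ have the same
degree $n$ and that the $\zeta_i^n$ are among them. The refinement is then the
pullback of an open covering of the image of the map
$u=(|g_j|/\sum_k|g_k|)_j$ to the standard simplex. So there is $\rho>0$ such
that for every $b$ in the simplex, $\{y\mid\|u(y)-b\|_1\leq\rho\}$ lies in some
$U_\alpha$.

Let $D(b,u)=\sum_{b_j\ne0}b_j\log(b_j/u_j)$. Pinsker's inequality states that
$D(b,u)\geq\frac12\|b-u\|_1^2$. For rational $b$, the function
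\[
\ell_b=\frac1n\sum_{b_j\ne0}b_j\log\frac{|g_j|}{b_j}
=\frac1n\Big(\log\sum_k|g_k|-D(b,u)\Big)
\]
lies in $\mathcal L$. Every point of the simplex has a neighborhood on which
$D(b,\cdot)<\rho^2/4$ for a suitable rational $b$. Finitely many such
neighborhoods cover the simplex. The corresponding $\ell_b$ and
$\gamma=\rho^2/4n$ are as required.
\sn
{\it Step 2. We may assume that at each point, $\ell_i\geq\ell-\gamma$ holds
for at most $c$ indices $i$.}

Take $c+1$ of the functions and subtract the first from the others. Where all
of them are finite, this defines a map to $\R^c$. Its image has measure zero.
For $K=\R$ this holds because $X(\C)$ has real dimension less than $c$. In the
nonarchimedean case, write the functions with sections of one degree. As $c>m$,
these sections satisfy a nontrivial homogeneous relation over $K$. At each
point, two of its terms have the same absolute value, so the image lies in
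finitely many affine hyperplanes.

Hence after adding small generic constants to the $\ell_i$ and halving
$\gamma$, no $c+1$ of them attain the maximum at the same point. By
compactness, it now suffices to decrease $\gamma$.
\sn
{\it Step 3.} For nonempty $S\subseteq\{1,\ldots,r\}$, put
\[
\ell_S=\frac1{|S|}\sum_{i\in S}\ell_i+\delta|S|,\qquad\mbox{where }\
\delta=\frac\gamma{2r^2}.
\]
Let $\ell^*=\max_S\ell_S\geq\ell$ and $\eta=\delta/2r$. Call $S$ \emph{leading}
at $y$ if $\ell_S\geq\ell^*-\eta$ there. In that case every $i\in S$ satisfies
$\ell-\ell_i\leq r(\delta r+\eta)\leq\gamma$. So $|S|\leq c$, and
$y\in U_{\alpha(i)}$ for all $i\in S$.

Suppose that two different sets $S,S'$ of size $k$ are leading at $y$. With the
second term omitted if $S\cap S'$ is empty, we have
\[
|S\cup S'|\,\ell_{S\cup S'}+|S\cap S'|\,\ell_{S\cap S'}
=k\ell_S+k\ell_{S'}+2\delta|S\setminus S'|^2 .
\]
The left side is at most $2k\ell^*$, and the right side is at least
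$2k\ell^*-2k\eta+2\delta>2k\ell^*$. This is a contradiction.

Fix $\pi\in K$ with $0<|\pi|<1$. For all sufficiently divisible $n$ there are
$g_S\in A_n$ with $|\pi|e^{n\ell_S}\leq|g_S|\leq e^{n\ell_S}$. If $n$ is large,
then $|g_S|_y\geq\frac12\max_{|S'|\leq c}|g_{S'}|_y$ forces $S$ to be leading
at $y$. We take $G_k=(g_S)_{|S|=k}$.
\end{proof}

\subsection{Gluing approximate zeros}\label{sectglue}
A form $f$ on $X$ is \textbf{pointwise isotropic} if for every $y\in X\an$ and
$z\in A_1$ not vanishing at $y$, the form over $H_y$ induced by $z^{-d}f$ has a
zero with nonzero gradient. If $\tau_d(H_y)\leq U$ for all $y$, then every sum
of $U+1$ base point free forms is pointwise isotropic, because at least $U+1$
of its coefficients are nonzero at each point.

\begin{lemma}\label{frames}
Take finitely many pointwise isotropic forms and $\eps>0$. There are $n\geq1$
and $h_1,\ldots,h_c\in A_{n+1}$ without common zero, with the following
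property. For each of the forms $f$ and each $k$, there are vectors $u,u'$ with
entries in $A_n$ such that
\[
f(su+tu')=h_k^d\,s^{d-1}t+\sum_{i=0}^dE_i\,s^{d-i}t^i,\qquad
|E_i|_y\leq\eps|h|_y^d\ \mbox{ for all }y,
\]
where $|h|_y=\max_k|h_k|_y$.
\end{lemma}
\begin{proof}
Fix $y$ and $z$ as above. Over $H_y$ there are vectors $u,u'$ with
$z^{-d}f(su+tu')=s^{d-1}t+\sum_{i\geq2}\gamma_is^{d-i}t^i$. Replacing them by
$\lambda u$ and $\lambda^{1-d}u'$ multiplies $\gamma_i$ by $\lambda^{d(1-i)}$,
so the $\gamma_i$ can be made arbitrarily small. We approximate the entries in
$\kappa(y)$, lift them to the local ring, and choose one denominator $b$, not
vanishing at $y$, for all entries and all of the forms. The numerators and the
section $zb$ then satisfy the desired identity, with small errors near $y$.

By compactness, we obtain a finite open covering $(U_\alpha)$, sections
$h_\alpha$, and for each $f$ vectors $u_\alpha,u'_\alpha$, such that on
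$U_\alpha$ the function $|h_\alpha|$ is bounded away from $0$ and all
coefficients of $f(su_\alpha+tu'_\alpha)-h_\alpha^ds^{d-1}t$ are bounded by
$2^{-d-1}\eps|h_\alpha|^d$. Multiplying by powers of the respective $z$, we
make the degrees independent of $\alpha$. With the families of
Lemma~\ref{colour} and a large integer $D$, set
\[
h_k=\sum_{g\in G_k}g^Dh_{\alpha(g)},\qquad
u=\sum_{g\in G_k}g^Du_{\alpha(g)},\qquad
u'=\sum_{g\in G_k}g^Du'_{\alpha(g)} .
\]
The following estimates are uniform in $y$ and $D$. All terms are
$O(\mu(y)^D)$. They are $O(2^{-D}\mu(y)^D)$ except for at most one $g\in G_k$,
and for this $g$ we have $y\in U_{\alpha(g)}$. Considering a $g$ with
$|g|_y=\mu(y)$, we find $|h|_y\gg\mu(y)^D$ for large $D$. In particular, the
$h_k$ have no common zero, and an exceptional $g$ satisfies
$|g^Dh_{\alpha(g)}|_y\leq2|h|_y$. Therefore
$|E_i|_y\leq\frac\eps2|h|_y^d+O(2^{-D}|h|_y^d)$.
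\end{proof}

\begin{proposition}\label{newton}
If $K$ is complete, then every sum of $cJ$ pointwise isotropic forms has a
nonsingular zero of some level.
\end{proposition}
\begin{proof}
We index the forms as $f_{b,k}$ with $b\in B$ and $1\leq k\leq c$. Choose
$\pi\in K^\times$ with $cJ(d+1)^2|\pi|\leq\frac16$. Apply Lemma~\ref{frames}
with $\eps=|\pi|/2$, using the index $k$ for $f_{b,k}$. This gives $u_{b,k}$,
$u'_{b,k}$ and $E_{b,k,i}$.

Let $\mathcal R$ be the graded ring with $\mathcal R_0=K$ and
$\mathcal R_j=A_{j(n+1)}$ for $j\geq1$. We choose generators of this
$K$-algebra: the $h_k$, and finitely many homogeneous $g$ of positive degree
with $|g|_y\leq\frac12|h|_y^{\deg g}$ for all $y$, including all
$E_{b,k,i}/\pi$. For $x\in\mathcal R$, let $\|x\|$ be the infimum of the sums of
the absolute values of the coefficients, over all expressions of $x$ as a
polynomial in these generators. This is submultiplicative. It is a norm, since
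$|x|_y\leq\|x\|\,|h|_y^j$ for $x\in\mathcal R_j$.

By \cite[Theorem 1.3.1]{Be}, $\lim_l\|g^l\|^{1/l}$ is the maximum of the values
at $g$ of the bounded multiplicative seminorms on $\mathcal R$. On the
$\mathcal R_j$ with $j\geq1$, such a seminorm has the form
$\lambda^j|\cdot|_y$, with $y\in X\an$ and $0\leq\lambda|h|_y\leq1$. So the
limit is at most $\frac12$ for our generators $g$, and there is $l$ with
$\|g^l\|\leq\frac12$ for all of them.

Take a large $M$, put $M'=dcM$, and consider tuples $t=(t_{b,k})$ in
$\mathcal R_{M'}$, with $\|t\|=\sum\|t_{b,k}\|$. Then
\[
\sum_{b,k}f_{b,k}\big(h^{Mb}u_{b,k}+t_{b,k}u'_{b,k}\big)=\Lambda(t)+E(t),
\qquad \Lambda(t)=\sum_{b,k}h_k^dh^{(d-1)Mb}t_{b,k},
\]
where $E(t)=\sum E_{b,k,i}h^{(d-i)Mb}t_{b,k}^i$. Both maps take values in
$\mathcal R_{d(M'+1)}$. On the ball $\|t\|\leq1$, the norm of $E$, its
Lipschitz constant and the norm of its differential are at most $\frac16$.

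Consider a monomial of degree $d(M'+1)$ in the generators. If it is divisible
by some $g^l$, its norm is at most $\frac12$. Otherwise, its degree in the
$h_k$ is $d^2cM-O(1)$. For large $M$ it is then divisible by some
$h_k^dh^{(d-1)Mb}$, by Lemma~\ref{mono}. Hence every
$x\in\mathcal R_{d(M'+1)}$ equals $\Lambda(t)+x'$ with $\|t\|\leq\frac65\|x\|$
and $\|x'\|\leq\frac35\|x\|$. By iteration, $x=\Lambda(t)$ for some $t$ with
$\|t\|\leq3\|x\|$.

Starting from $t_0=0$, we choose such a preimage $t_{i+1}-t_i$ of
$-(\Lambda+E)(t_i)$. Since $(\Lambda+E)(t_{i+1})=E(t_{i+1})-E(t_i)$, induction
gives $\|t_{i+1}-t_i\|\leq2^{-i-1}$. The limit is a zero of $\Lambda+E$ in the
unit ball. The differential there differs from $\Lambda$ by an operator of norm
at most $\frac16$, so it is surjective. We have found a nonsingular zero of
level $n+(n+1)M'$.
\end{proof}

\subsection{Raising the level}
We will need one level that works at all places of $\Q$. Let $X$ be a polarized
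scheme over any field $K$ of characteristic $0$.

\begin{lemma}\label{level}
There is $N_0$, depending only on $(X,L)$ and $d$, $m$, with the following
property. If each of $J$ forms on $X$ has a nonsingular zero of level less than
$N$ over an extension $K'|K$, and $N\geq N_0$, then their sum has a nonsingular
zero of level $N$ over $K'$.
\end{lemma}
\begin{proof}
Choose $z_1,\ldots,z_c\in A_1$ without common zero. Then $\bigoplus A_n$ is
generated as a $K[z]$-module in degrees at most some $e_0$, and this remains
true over $K'$. Index the forms by $B$, and let $x_b$ be the given zeros, of
levels $N_b$. Put $M=\lceil N/dc\rceil$ and choose monomials $s_b$ of degree
$N-N_b$ which divide $z^{Mb}$. Then $(s_bx_b)_b$ is a zero of level $N$. The
image of the differential there contains all
$s_b^{d-1}A_{d(N_b+1)}A_{N-N_b}$, and hence the part of degree $d(N+1)$ of the
ideal generated by the $z^{(d-1)Mb}$. By Lemma~\ref{mono}, this part is all of
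$A_{d(N+1)}$ once $dN-e_0\geq(d^2-1)cM$, which holds for large $N$.
\end{proof}

\subsection{Removing base points}
Let $F|K$ be finitely generated of transcendence degree at most $m$. A diagonal
form over $F$ \textbf{covers} $F|K$ if for every valuation of $F$ that is
trivial on $K$, one of its coefficients is a unit.

\begin{lemma}\label{bpf}
Take finitely many forms, each a sum of $m+1$ forms that cover $F|K$. After
multiplying the coefficients by nonzero $d$-th powers, they become base point
free forms on a common model of $F|K$.
\end{lemma}
\begin{proof}
By resolution of singularities, there is a model $X$ on which every coefficient
$a$ defines a morphism to $\mathbb P^1$, with divisor of poles $D_a$. Every
point of $X$ is the center of a valuation, so each covering form has a
coefficient that is a unit there. Choose $L$ such that all $L(-D_a)$ are
globally generated. A nonzero section $s$ of $L(-D_a)$ gives $as^d\in A_d$, and
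$s$ can be chosen nonzero at finitely many given points outside of $D_a$. For
each form, we treat its $m+1$ summands in turn. Each time, we take for these
points the generic points of the common zero set of the coefficients already
chosen. The dimension of this set drops at every step.
\end{proof}

\begin{proposition}\label{cover}
Assume that $F$ is admissible and, if $m>0$, that $\tau_{d,m-1}(K)\leq T$.
Every diagonal form over $F$ whose number of variables exceeds a bound
depending only on $d$, $m$, $T$ and $G$ has a subform which is a sum of $G$
base point free forms on a model of $F|K$.
\end{proposition}
\begin{proof}
By Lemma~\ref{bpf}, it suffices to find numbers $n_j$, depending only on $d$,
$m$, $T$, such that for every intermediate field $K_1$ with
$\mbox{\rm trdeg}\,F|K_1=j$, every diagonal form in $n_j$ variables has a
subform that covers $F|K_1$. We can take $n_0=1$. Let $j>0$, and put $U=d^mT$
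and $n_j=(1+c(U+1)(m+1))\,n_{j-1}$.

Choose $\theta\in F$ transcendental over $K_1$. The first $n_{j-1}$ variables
give a subform $g$ that covers $F|K_1(\theta)$. Take a model of $F|K_1$ on
which $\theta$ and the coefficients of $g$ are morphisms to $\mathbb P^1$. The
closed set where no coefficient is a unit misses the generic fiber of $\theta$,
so it has finite image under $\theta$. Choose a nonconstant
$\pi\in K_1(\theta)$ which vanishes on this image. It remains to provide units
for the valuations $w$ of $F$ that are trivial on $K_1$ and satisfy $w\pi>0$.

Give $K_2=K_1(\pi)$ the $\pi$-adic absolute value. By induction and
Lemma~\ref{bpf}, the remaining variables give a subform $f_1+\ldots+f_c$, where
each $f_k$ is a sum of $U+1$ base point free forms on a model $X$ of $F|K_2$.
For $y\in X\an$, the valuation of $\kappa(y)$ is nontrivial, and trivial on
$K$. Its value group has rational rank at most $m$. Its residue field has
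transcendence degree less than $m$ over $K$, and it is admissible by part 3) of
Lemma~\ref{basic}. Part 2) of that lemma gives $\tau_d(H_y)\leq U$, so the
$f_k$ are pointwise isotropic. Lemma~\ref{frames} with $\eps=\frac12$ and
$s=t=1$ provides values $b_k$ of $f_k$ such that
\[
|b_k-h_k^d|_y<|h|_y^d\qquad\mbox{for all }y\in X\an .
\]
We add to $g$ the coefficients $b_k/h_k^d\in F$, for all $k$ with $b_kh_k\ne0$.
The result is a subform of the given form.

Now take $w$ as above. The valuation ring $\cO_w[1/\pi]$ contains $K_2$, so it
has a center on $X$. The rule
$a\mapsto\sup\{\rho\in\Q\mid wa\geq\rho\,w\pi\}$ induces a rank 1 valuation on
its residue field. This defines a point $y\in X\an$ such that for $a$ in the
local ring of the center, $|a|_y<1$ implies $wa>0$. Choose $h_k\ne0$ with
$w(h_k/h_i)\leq0$ for all $h_i\ne0$. Then $|h_k|_y=|h|_y$. Consequently
$w(b_k/h_k^d-1)>0$, and $b_k/h_k^d$ is a unit.
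\end{proof}

\section{Function fields over complete fields and over $\Q$}\label{sectpf}
To bound $\tau_{d,m}(K)$ it suffices to consider finitely generated $F|K$,
since the coefficients of a form, and a representation of $-1$ as a sum of
squares, involve only finitely many elements.

\subsection{Proof of Theorem~\ref{transfer}, and of Theorem~\ref{main} for
$\Q_p$ and $\R$}
Let $K$ be $\Q_p$, $\R$, or a field as in condition b) of
Theorem~\ref{transfer}. There is $U$ such that $\tau_d(H_y)\leq U$ for all
points $y$ of all models of admissible extensions of transcendence degree at
most $m$. In the nonarchimedean cases, this is Corollary~\ref{U}. For $K=\R$ we
can take $U=1$, because $H_y$ is $\R$ or $\C$ and is admissible by
Lemma~\ref{basic}.

By induction on $m$, Proposition~\ref{cover} applies with $G=cJ(U+1)$. The
resulting subform is a sum of $cJ$ pointwise isotropic forms, so it is
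isotropic by Proposition~\ref{newton}. This bounds $\tau_{d,m}(K)$ in terms of
$d$, $m$ and $U$. For $K=\Q_p$, the bound is independent of $p$.

Conversely, assume condition a). All extensions of $K$ contain $\Q_p$ and are
therefore admissible. We have $\tau_e\leq\tau_d$ whenever $e\mid d$. Clearly,
$\fd(K,v)\leq\tau_p(K)$. Coefficients whose values are distinct modulo $d'vK$
give an anisotropic form, so $(vK:d'vK)\leq\tau_{d'}(K)$. Every extension of
$Kv$ is the residue field of an extension of $(K,v)$ of the same transcendence
degree, and lifts of anisotropic forms are anisotropic. Hence
$\tau_{d',m}(Kv)\leq\tau_{d,m}(K)$.\qed

\subsection{A mean value estimate}
Let $X$ be a model of an extension $F|\Q$ of transcendence degree $m$. Let
$\Lambda_n\subset A_n$ be the lattice spanned by the monomials of degree $n$ in
a basis of $A_1$. We use a $\Z$-basis of each $\Lambda_n$ as coordinates. The
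level $N$ is fixed and large in terms of $X$. Implied constants may depend on
$X$ and $N$, but the integers
\[
C_1=4(2d)^m,\qquad C_2=4d^2C_1+2,\qquad C_3=(2C_2)^{d-1}
\]
do not.

\begin{lemma}\label{prod}
Take $1\leq j<d$ and subspaces $I\subseteq A_N\otimes\R$ and
$I'\subseteq A_{jN}\otimes\R$. The span $II'\subseteq A_{(j+1)N}\otimes\R$ of
their products satisfies $\codim II'\leq C_1(\codim I+\codim I')$.
\end{lemma}
\begin{proof}
We extend scalars to $\C$ and use the $L^2$-norms on $X(\C)$. Choose
orthonormal bases $(e_i)$ of $A_N$ and $(e'_l)$ of $A_{jN}$ which contain bases
of $I$ and $I'$. Let $\Pi$ be the orthogonal projection onto $(II')^\perp$, and
$\sigma=\sum_{i,l}\|\Pi(e_ie'_l)\|^2$. This is the squared Hilbert--Schmidt
norm of $\Pi\mu$, and hence of $\mu^*\Pi$. By (\ref{finski}),
$\sigma\geq\frac12(N/2)^m\codim II'$. On the other hand, only pairs with
$e_i\notin I$ or $e'_l\notin I'$ contribute to $\sigma$. By (\ref{tian}), the
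sum of $\|e_ie'_l\|^2$ over either index, with the other one fixed, is at most
$2(dN)^m$. So $\sigma\leq2(dN)^m(\codim I+\codim I')$.
\end{proof}

A random element of a lattice of rank $r$, depending on $P$, will be called
\textbf{$P^j$-diffuse} if it has size $O(P^j)$ and takes each value with
probability $\ll P^{-jr+\eps}$.

\begin{lemma}\label{diffuse}
Let $1\leq j<d$. For $1\leq l\leq C_2$, let $x_l\in\Lambda_N$ be $P$-diffuse
and $y_l\in\Lambda_{jN}$ be $P^j$-diffuse, all of them independent. Then
$\sum x_ly_l$ is $P^{j+1}$-diffuse in $\Lambda_{(j+1)N}$.
\end{lemma}
\begin{proof}
Expand the coordinates in base $P$, so that $y_l=\sum_{i<j}P^iy_{li}$ with
$y_{li}=O(P)$. The tuples $(x_l,y_{l0},\ldots,y_{l,j-1})$ are independent and
$P$-diffuse. Consider the system of quadratic forms
\[
Q(x,y_0,\ldots,y_{j-1})=(xy_0,\ldots,xy_{j-1}).
\]
A subspace of codimension $k$ of its domain contains some
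$I\oplus(I')^{\oplus j}$ with $\codim I\leq k$ and $\codim I'\leq jk$. If
$\beta\cdot Q$ vanishes on it, then all $j$ components of $\beta$ annihilate
$II'$. By Lemma~\ref{prod}, Theorem~\ref{dec} applies with $C=d^2C_1$.

Let $r$ be the rank of $\Lambda_{(j+1)N}$. It follows that the tuple of the
$z_i=\sum_lx_ly_{li}$ takes each value with probability $\ll P^{-2jr+\eps}$. A
given value of $\sum P^iz_i$ arises from $O(P^{(j-1)r})$ tuples. Indeed,
$z_0,\ldots,z_{j-2}$ are $O(P^2)$ and are successively determined modulo $P$,
and they determine $z_{j-1}$.
\end{proof}

\begin{proposition}\label{mean}
Let $f$ be a sum of at least $2C_3$ base point free forms with coefficients in
$\Lambda_d$. For every large $N$, the averages $S(\alpha)$ attached to the
system $\Phi_N$ of $R=\dim A_{d(N+1)}$ forms satisfy
\begin{equation}\label{half}
\int_{[0,1]^R}|S(\alpha)|^{1/2}\,d\alpha\ \ll\ P^{-dR+\eps}.
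\end{equation}
\end{proposition}
\begin{proof}
Let $x_1,\ldots,x_d$ be independent random elements of $\Lambda_N$. Each is the
difference of two independent uniformly distributed points of a box, namely
$|x|\leq2P$ for $x_1,\ldots,x_{d-1}$, and $|x|\leq P/10$ for $x_d$. They are
$P$-diffuse and have nonnegative characteristic functions. Hence
$\varphi_j(\beta):=\E\,\mathbf e(\beta(x_1\cdots x_j))\geq0$ for all real linear
forms $\beta$ on $\Lambda_{jN}$.

Put $Z_1=x_1$, and let $Z_{j+1}$ be the sum of $C_2$ independent copies of
$x_{j+1}Z_j$, where the two factors are independent. By Lemma~\ref{diffuse},
$Z_j$ is $P^j$-diffuse. We claim that
\[
\varphi_j(\beta)^{k_j}\ \leq\ \E\,\mathbf e(\beta(Z_j)),\qquad k_j=C_2^{j-1}.
\]
This is clear for $j=1$. If it holds for $j$, then Jensen's inequality gives
\[
\varphi_{j+1}(\beta)^{k_j}\ \leq\
\E\,\varphi_j\big(\beta(x_{j+1}\,\cdot\,)\big)^{k_j}\ \leq\
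\E\,\mathbf e(\beta(x_{j+1}Z_j)),
\]
and we raise this to the power $C_2$.

Let $S_0(\beta)$ be the average of $\mathbf e(\beta(x^d))$ over
$x\in\Lambda_N$, $|x|\leq P/2$. The distributions of $x_1,\ldots,x_{d-1}$
dominate a constant multiple of the uniform distribution on $|h|\leq2P$. The
characteristic function of $x_d$ is $\gg1$ at all frequencies whose coordinates
are within $1/P$ of integers. So (B1) yields
$|S_0(\beta)|^{2^{d-1}}\ll P^\eps\varphi_d(d!\beta)$, and therefore
\[
|S_0(\beta)|^{C_3}\ \ll\ P^\eps\,\E\,\mathbf e(d!\,\beta(Z_d)).
\]

Take a base point free summand $g=\langle a_1,\ldots,a_r\rangle$ of $f$. It
contributes the factor $S_g(\alpha)=\prod_iS_0(\alpha(a_i\,\cdot\,))$ to
$S(\alpha)$. With independent copies $Z^{(i)}$ of $Z_d$, orthogonality gives
\[
\int|S_g|^{C_3}\ \ll\ P^\eps\,\mbox{\rm Prob}\Big(\sum_ia_iZ^{(i)}=0\Big).
\]
For large $N$ we have $\sum a_iA_{dN}=A_{d(N+1)}$, so the equation on the right
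defines a linear subspace of codimension $R$. As the $Z^{(i)}$ are
$P^d$-diffuse, the probability is $\ll P^{-dR+\eps}$. Now apply H\"older's
inequality to $2C_3$ of the factors $|S_g|^{1/2}$, and bound the others by $1$.
\end{proof}

The next step is a routine application of the circle method.

\begin{lemma}\label{circle}
Let $\Phi$ be a system of $R$ integral forms of degree $d$ in $n>dR$ variables
which satisfies (\ref{half}). If it has nonsingular zeros over $\R$ and over
all $\Q_p$, then it has a nontrivial integral zero.
\end{lemma}
\begin{proof}
Fix a small $\delta>0$. By (B2) and (\ref{half}), the integral of $|S|$ outside
of $\mathfrak M(\delta)$ is $o(P^{-dR})$. The major arcs have measure
$\ll P^{(2R+1)\delta-dR}$. So the error term in (B3), and even its square root,
has integral $o(P^{-dR})$ over them. With $Y=P^\delta$, (\ref{half}) now gives
\[
\sum_{q\leq Y}\sum_a|S_{a,q}|^{1/2}\cdot
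\int_{|\gamma|\leq Y}|I(\gamma)|^{1/2}d\gamma\ \ll\ Y^\eps .
\]
Both factors are $\gg1$, so both are $\ll Y^\eps$.

Moreover, $S_{a,q}I(\gamma)\ll\max\{q,|\gamma|\}^{-\kappa}$. To see this,
choose $P$ such that $P^\delta$ is about half of this maximum. Then
$a/q+P^{-d}\gamma$ lies in $\mathfrak M(2\delta)\setminus\mathfrak M(\delta)$,
and we compare (B2) with (B3). Taking $\gamma=0$ or $q=1$ and summing over
dyadic ranges, we find that $\mathfrak S=\sum_{q,a}S_{a,q}$ and
$\mathfrak J=\int I(\gamma)\,d\gamma$ converge absolutely. Hence there are
$(\mathfrak S\mathfrak J+o(1))P^{n-dR}$ zeros with $|x|\leq P/2$.

The series $\mathfrak S$ is the absolutely convergent product of the $p$-adic
densities, which are positive by Hensel's Lemma. By Fourier inversion,
$\mathfrak J$ is the value at $0$ of the continuous density of the image under
$\Phi$ of the Lebesgue measure on the box. It is positive because, by
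homogeneity, $\Phi$ has a nonsingular real zero in the interior of the box. So
the number of zeros tends to infinity with $P$.
\end{proof}

\subsection{Proof of Theorem~\ref{main} for $\Q$}
We use induction on $m$. Let $F|\Q$ be admissible and finitely generated of
transcendence degree $m$. With $U=U(d,m)$ from Corollary~\ref{U}, set
\[
G=\max\{cJ^2(U+1),\ 2C_3,\ 2d^{m+1}\}.
\]
By Proposition~\ref{cover}, it suffices to show that a sum $f$ of $G$ base
point free forms on a model $X$ of $F|\Q$ is isotropic. We may assume that its
coefficients lie in $\Lambda_d$.

Let $g$ be a sum of $cJ(U+1)$ of these forms. We apply
Proposition~\ref{newton} after base change to $\Q_p$ and to $\R$. The bound
$\tau_d(H_y)\leq U$ holds over $\Q_p$ by Corollary~\ref{U}. It holds over $\R$
because $X$ has no real point if $d$ is even. So $g$ has a nonsingular zero
over each completion of $\Q$.

We claim that the least level of such a zero over $\Q_p$ is bounded
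independently of $p$. Suppose that it tends to infinity along a sequence of
primes $p_i$. Let $k$ be a nonprincipal ultraproduct of the $\F_{p_i}$, which
is a $C_1$ field of characteristic $0$. By Corollary~\ref{U} and
Proposition~\ref{newton}, $g$ has a nonsingular zero of some level $N$ over
$k((t))$. For fixed $N$, this is a first order statement. By \cite{AK},
$k((t))$ is elementarily equivalent to the corresponding ultraproduct of the
$\Q_{p_i}$. So the statement holds in infinitely many $\Q_{p_i}$, a
contradiction.

The form $f$ contains $J$ disjoint summands like $g$. By Lemma~\ref{level}, for
every large $N$ the system $\Phi_N$ of (\ref{Phi}) has nonsingular zeros over
all completions of $\Q$. It satisfies (\ref{half}) by Proposition~\ref{mean}.
It has at least $G\dim A_N$ variables and $R=(d^m+o(1))\dim A_N$ equations, so
for large $N$ there are more than $dR$ variables. By Lemma~\ref{circle}, $f$
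has a nontrivial zero of level $N$ over $\Q$.\qed

\subsection{Proof of Corollaries~\ref{systems} and~\ref{fg}}\label{sectcor}
Brauer's theorem \cite{Br} states that $r$ forms of degrees at most $d$ have a
common nontrivial zero once the number of variables exceeds a bound depending
only on $r$, $d$ and the $\tau_e(F)$ with $e\leq d$. Birch's theorem
\cite{Bi1} (see also \cite{LS}) states the same for forms of odd degrees, using
only odd $e$. So Corollary~\ref{systems} follows from Theorem~\ref{main}.
Corollary~\ref{fg} follows from that theorem in characteristic $0$. A field of
transcendence degree $m$ over $\F_p$ is $C_{m+1}$ \cite{La1,Na}, which settles
the remaining case.\qed

\end{document}
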